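# Solenoidal approximation and the divergence equation in arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$ and $1<q<\infty$. We prove that on every bounded open set $\Omega\subset\mathbb R^n$, each divergence-free field in $W^{1,q}_0(\Omega)$ is a limit of divergence-free test fields. This settles a problem going back to Lions, Heywood and Ladyzhenskaya–Solonnikov, and gives uniqueness for the Stokes problem without boundary regularity. We also characterize the open sets of finite measure on which the divergence has a bounded right inverse, and we treat arbitrary moving domains. All of this follows from one theorem: a field dominated by $g\in W^{1,q}$, with divergence in $L^q$, can be replaced by a $W^{1,q}$ field that has the same divergence and is dominated by $Cg$.

## 1. Introduction

Throughout, $n\ge2$, $1<q<\infty$ and $q'=q/(q-1)$. Constants $C$, and those implicit in $\asymp$, depend only on $n$ and $q$ unless indicated by a subscript. Functions in $W_0^{1,q}(\Omega)$ are extended by zero. For an open set $\Omega\subset\mathbb R^n$, let $C^\infty_{c,\sigma}(\Omega)$ be the space of divergence-free test fields, and put
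$$
V_q(\Omega)=\overline{C^\infty_{c,\sigma}(\Omega)}^{\,W^{1,q}},\qquad
\widehat V_q(\Omega)=\{u\in W^{1,q}_0(\Omega)^n:\operatorname{div}u=0\}.
$$
These are the two natural spaces of incompressible no-slip velocities.

### Previous results

Whether $V_q=\widehat V_q$ was studied by Lions [L], Heywood [H], and Ladyzhenskaya and Solonnikov [LS]. Heywood showed that equality can fail in unbounded domains, where a field may carry flux to infinity. For bounded domains, the main known cases of equality are:

- Lipschitz domains, and more generally John domains, through a right inverse of the divergence (Bogovskii [B]; Acosta, Durán and Muschietti [ADM]).
- Domains with the segment property, for $n=2,3$ and $q=2$ (Wang and Yang; see [DW, §1.1]).
- Planar domains whose complement has finitely many components (Šverák; see [DW, §2]).
- Planar domains with $|\partial\Omega|=0$ when $q>2$, and planar domains whose complement is a finite disjoint union of closed sets, each connected or Ahlfors regular of dimension less than two, when $q\le2$ (Del Nin and Wu [DW]).

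The general bounded case is recorded as open in [G, §§III.4, III.7] and [DW], even for $n=q=2$.

A related problem is to determine when $\operatorname{div}:W_0^{1,q}(\Omega)^n\to L^q_0(\Omega)$ is onto, where $L^q_0$ denotes the functions of mean zero. The John condition is sufficient [ADM]. For $q\neq n$ it is also necessary among domains with a separation property ([ADM]; Jiang, Kauranen and Koskela [JKK]). On rougher domains there are weighted substitutes, due to Durán, Muschietti, Russ and Tchamitchian [DMRT] and, for moving Hölder domains, to Saari and Schwarzacher [SS].

### New results

Fix $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Let $\chi_R=\chi(\cdot/R)$.

**Theorem A (density).** *If $\Omega\subset\mathbb R^n$ is open and has finite measure, then $V_q(\Omega)=\widehat V_q(\Omega)$.*

*For an arbitrary open set, flux at infinity is the only obstruction: $u\in\widehat V_q(\Omega)$ belongs to $V_q(\Omega)$ if and only if*
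$$
\lim_{R\to\infty}\int_\Omega p\,u\cdot\nabla\chi_R=0\quad\text{for all }p\in L^\infty(\Omega)\text{ with }\nabla p\in W^{-1,q'}(\Omega)^n. \tag{1}
$$
*In particular, the spaces coincide if $\liminf_{R\to\infty}R^{-q'}|\Omega\cap B(0,R)|<\infty$. This covers every open set when $q\le n/(n-1)$.*

Consequently, on any bounded open set and for any $f\in H^{-1}(\Omega)^n$, there is exactly one $u\in H_0^1(\Omega)^n$ with $\operatorname{div}u=0$ and $-\Delta u+\nabla p=f$ for some distribution $p$. Indeed, the difference of two solutions lies in $\widehat V_2$ and is orthogonal to $V_2$.

The main work goes into the following statement, in which no domain appears.

**Theorem B (dominated solutions).** *Let $0\le g\in W^{1,q}(\mathbb R^n)$, and let $v$ be a measurable field with $|v|\le g$ and $\operatorname{div}v\in L^q(\mathbb R^n)$. Then there is $u\in W^{1,q}(\mathbb R^n)^n$ with*
$$
\operatorname{div}u=\operatorname{div}v,\qquad |u|\le Cg,\qquad \|\nabla u\|_q\le C\big(\|\operatorname{div}v\|_q+\|\nabla g\|_q\big).
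$$

Its dual form describes all pressures. We norm $W_0^{1,q}(\Omega)$ by $\|\varphi\|=\|\nabla\varphi\|_q$ if $|\Omega|<\infty$, and by $\|\varphi\|=\|\varphi\|_q+\|\nabla\varphi\|_q$ otherwise. The dual norm, possibly infinite for a distribution on $\Omega$, is written $\|\cdot\|_{-1}$.

**Theorem C (pressures).** *For every open set $\Omega$ and every $p\in L^{q'}_{\rm loc}(\Omega)$,*
$$
\|\nabla p\|_{-1}\asymp\inf\Big\{\|p_0\|_{L^{q'}(\Omega)}+\big\|\,|Dp_1|\,\big\|_{-1}:\ p=p_0+p_1,\ p_1\in BV_{\rm loc}(\Omega)\Big\}.
$$
*Consequently, $\|\nabla(\Phi\circ p)\|_{-1}\le C\|\nabla p\|_{-1}$ for every $1$-Lipschitz $\Phi:\mathbb R\to\mathbb R$.*

Next let $0<|\Omega|<\infty$. Let $\mathcal B_q(\Omega)\in(0,\infty]$ be the best constant such that every $f\in L^q_0(\Omega)$ is the divergence of some $u\in W_0^{1,q}(\Omega)^n$ with $\|\nabla u\|_q\le\mathcal B_q(\Omega)\|f\|_q$.

For a measurable $E\subset\Omega$, let $\operatorname{Mod}_q(E)$ be the infimum of $\int|\nabla g|^q$ over all $0\le g\in\operatorname{Lip}_c(\Omega)$ such that
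$$
\int_{\Omega\cap\partial^*S}g\,d\mathcal H^{n-1}\ge1
$$
for every $S\subset\Omega$ of locally finite perimeter in $\Omega$ with $|S\triangle E|\le|E|/2$. Put
$$
K_q(\Omega)^q=\sup_{0<|E|\le|\Omega|/2}|E|^{q-1}\operatorname{Mod}_q(E).
$$

**Theorem D (the divergence equation).**

*(a) Let $\Omega$ be open and $f\in L^q(\Omega)$. Then $f\in\operatorname{div}W_0^{1,q}(\Omega)^n$ if and only if some $0\le g\in W_0^{1,q}(\Omega)$ satisfies $|\int_\Omega fp|\le\int_\Omega g|\nabla p|$ for all $p\in C_c^\infty(\mathbb R^n)$.*

*(b) If $0<|\Omega|<\infty$, then $\mathcal B_q(\Omega)\asymp1+K_q(\Omega)$.*

Thus the inf-sup condition is equivalent to a scalar isoperimetric condition.

**Theorem E (moving domains).**

*(a) Let $\mathcal O\subset\mathbb R^{1+n}$ be any bounded open set, with time slices $\mathcal O_t$, and let $1\le\rho<\infty$. The spatially divergence-free fields in $C_c^\infty(\mathcal O)^n$ are dense in*
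$$\{u\in L^\rho(\mathbb R;W^{1,q}(\mathbb R^n)^n):\ u(t)\in\widehat V_q(\mathcal O_t)\text{ for a.e. }t\}.$$

*(b) Let $\Omega,\Omega_j$ be bounded open sets. Suppose every element of $W_0^{1,q}(\Omega)$ is a $W^{1,q}$ limit of elements of $W_0^{1,q}(\Omega_j)$. Then every element of $\widehat V_q(\Omega)$ is a $W^{1,q}$ limit of elements of $V_q(\Omega_j)$.*

By Theorems A and E(b), Mosco convergence of the scalar spaces implies Mosco convergence of the solenoidal spaces. So, for subsets of a fixed ball, the Stokes problem is stable under every domain perturbation under which the Dirichlet Laplacian is stable. Compare [BFO], where a solenoidal approximation property is part of the assumed convergence.

We do not treat $q=1$ or higher-order spaces. Our construction is nonlinear and does not give time-derivative estimates like those of [SS].

### Method

We split the field into smooth pieces at dyadic scales. We then cut off the $i$-th component of each piece by a function that varies slowly in the direction $e_i$. The divergence error is small, and we show that it is the divergence of a small field supported where $g$ is still large. This allows iteration.

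Directional cut-offs followed by iteration are an idea of Bourgain and Brezis [BB]. For $q=n$ and $g$ a cut-off function, Theorem B is essentially their passage from $L^\infty$ solutions to $L^\infty\cap W^{1,n}$ solutions. We also use Rubio de Francia's algorithm [R] and Maz'ya's truncation method [M]. The potentials $G_r$ below are suggested by Lipschitz truncation, and the proof of Theorem D(b) follows the pattern of the Cheeger–Maz'ya inequalities.

## 2. Preliminaries

**Lemma 1.** *Let $f,g\in L^1_{\rm loc}(\mathbb R^n)$ with $g\geq0$. If $|\int fp|\le\int g|\nabla p|$ for all $p\in C_c^\infty(\mathbb R^n)$, then $f=\operatorname{div}v$ for some $v$ with $|v|\le g$.*

*Proof.* The functional $g\nabla p\mapsto-\int fp$ has norm at most one on a subspace of $L^1(\mathbb R^n;\mathbb R^n)$. By Hahn–Banach it is represented by a field $e$ with $|e|\le1$. Take $v=ge$. ∎

For $h\ge0$ write $I_Rh(x)=\int_{B(x,R)}h(y)|x-y|^{1-n}dy$. Polar coordinates give
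$$
R^{-n}\int_{B(x,R)}\Big(\int_{[x,\xi]}h\,d\mathcal H^1\Big)d\xi\le I_Rh(x). \tag{2}
$$
This yields the standard inequalities, for $g\in C^1(\mathbb R^n)$ and $|x-y|\le R$,
$$
|g(x)-g(y)|\le C I_{2R}|\nabla g|(x)+CI_{2R}|\nabla g|(y), \tag{3}
$$
$$
|g(x)|\le CI_R|\nabla g|(x)+CR^{-n}\int_{B(x,R)}|g|. \tag{4}
$$

### Admissible weights

Put $s=(1+q)/2\in(1,q)$. Let $M_i$ be the centred one-dimensional maximal operator in direction $e_i$, and let $\mathcal M=\sum_iM_i$. Fix a bound $\kappa=\kappa(n,q)\ge n$ for $\mathcal M$ on $L^{q/s}(\mathbb R^n)$.

Call $F\ge0$ *admissible* if it is bounded, continuous, belongs to $L^q(\mathbb R^n)$, and satisfies
$$
M_i(F^s)\le2\kappa F^s\quad\text{everywhere, for }i=1,\dots,n. \tag{5}
$$
Positive multiples of admissible weights are admissible.

**Lemma 2.** *Every $h\in C_c(\mathbb R^n)$ has an admissible majorant $F\ge|h|$ with $\|F\|_q\le2\|h\|_q$.*

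*Proof.* Put $F^s=\sum_{m\ge0}(2\kappa)^{-m}\mathcal M^m(|h|^s)$. The series converges uniformly and in $L^{q/s}$. Its terms are continuous because $\mathcal M$ preserves bounded uniformly continuous functions. Sublinearity gives (5). ∎

For admissible $F$ and $r,\lambda>0$, define
$$
a_r(x)=r\min_{\overline B(x,r)}F,\qquad d_\lambda(x)=\operatorname{dist}(x,\{F\le\lambda\}),
$$
$$
G_r(x)=\int_0^r\min_{\overline B(x,t)}F\,dt=\int_0^\infty\min(r,d_\lambda(x))\,d\lambda .
$$
The two integrals agree because $\min_{\overline B(x,t)}F>\lambda$ exactly when $d_\lambda(x)>t$.

**Lemma 3.** *Let $\Lambda\ge1$.*

*(a) $a_r\le G_r\le rF$, $\ G_{r/2}\le G_r\le2G_{r/2}$, and $a_r\le2(G_r-G_{r/2})$.*

*(b) $r^{1-n}\int_{B(x,\Lambda r)}F\le C_\Lambda a_r(x)$. Moreover, $a_r(y)\le C_\Lambda a_r(x)$ if $|x-y|\le\Lambda r$, and $I_{\Lambda r}F\le C_\Lambda G_r$.*

*(c) $|G_r(x)-G_r(y)|\le\int_{[x,y]}F\,d\mathcal H^1$. In particular, $G_r$ is Lipschitz and $|\nabla G_r|\le F$.*

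*Proof.* Part (a) holds because $\min_{\overline B(x,t)}F$ is nonincreasing in $t$.

For (b), apply (5) in each variable in turn and use Jensen's inequality. This shows that the mean of $F$ over any axis-parallel cube centred at $y$ is at most $CF(y)$. Taking $y$ to be a minimum point in $\overline B(x,r)$ gives the first claim. The second follows since a minimum is at most a mean. Splitting into dyadic annuli and using (a) gives
$$I_{\Lambda r}F\le C_\Lambda\sum_{j\ge0}a_{2^{-j}r}\le C_\Lambda G_r.$$

For (c), note that $d_\lambda$ is $1$-Lipschitz and vanishes where $F\le\lambda$. Hence $|G_r(x)-G_r(y)|\le|x-y|\max(F(x),F(y))$. Now subdivide the segment and use the continuity of $F$. ∎

### A Poincaré inequality that avoids large values of $G_r$

Fix a radial $0\le\phi\in C_c^\infty(B(0,1))$ with integral one, and let $\phi_r=r^{-n}\phi(\cdot/r)$. For $p\in C_c^\infty(\mathbb R^n)$ and a ball $B$, let $m_B$ be the least median of $p$ on $B$. The function $x\mapsto m_{B(x,r)}$ is Lipschitz. Let $p_r$ be its convolution with $\phi_r$.

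**Lemma 4.** *There is $C_1=C_1(n,q)\ge1$ with the following property. Let $F$ be admissible, $T>0$, and $J=I_{4r}\big(|\nabla p|1_{\{G_r\le C_1T\}}\big)$. Then*

*(i) $|p(y)-p_r(y)|\le CJ(y)$ if $G_r(y)\le T$;*

*(ii) $r|\nabla p_r(y)|+|p_{r/2}(y)-p_r(y)|\le CJ(y)$ if $a_r(y)\le T$.*

*Proof.* Write $h=|\nabla p|1_{\{G_r\le C_1T\}}$. In both cases $a_r(y)\le T$. By Lemma 3, the mean of $G_r$ over $B(y,r)$ is at most $CT$. So for a suitable $C'\ge1$, the set $Y=B(y,r)\cap\{G_r\le C'T\}$ fills at least half of $B(y,r)$.

Let $y'\in Y$, and let $B$ be a ball of radius $r$ or $r/2$ with centre in $B(y,r)$. Then $B\subset B(y',3r)$. By (2) and Lemma 3(b), the mean over $\xi\in B$ of $\int_{[y',\xi]}F$ is at most $CT$. By Chebyshev's inequality and Lemma 3(c), we can choose $C_1$ so that $[y',\xi]\subset\{G_r\le C_1T\}$ for at least three quarters of the points $\xi\in B$.

For at least half of the points $\xi\in B$, the median $m_B$ lies between $p(y')$ and $p(\xi)$. Hence, for at least a quarter of them,
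$$
|p(y')-m_B|\le|p(y')-p(\xi)|\le\int_{[y',\xi]}h .
$$
Averaging over these $\xi$ and using (2), we obtain
$$|p(y')-m_B|\le CI_{3r}h(y').$$

In case (i) we may take $y'=y$, and $p_r(y)$ is an average of such medians. This proves (i).

For two such balls $B,B'$, averaging over $y'\in Y$ gives
$$
|m_B-m_{B'}|\le Cr^{-n}\int_{B(y,r)}I_{3r}h\le Cr^{1-n}\int_{B(y,4r)}h\le CJ(y).
$$
This proves (ii), since $\int\nabla\phi_r=0$ and $\int(\phi_{r/2}-\phi_r)=0$. ∎

## 3. The directional cut-off

Put
$$
\beta=\frac{s(n-1)}{sn-1}\in(0,1).
$$
For $\tau\ge1$ let $\delta=C_2\tau^{-1/\beta}$, where $C_2=C_2(n,q)$ is fixed in the next proof. The essential point is that
$$
\delta\tau\to0\quad\text{as }\tau\to\infty. \tag{6}
$$
For admissible $F$ define
$$
\mu_r=\frac1r\,1_{\{1/r\le\delta F\}}+\frac\delta\tau\,a_rF\,1_{\{G_r\le\tau\}} .
$$
Telescoping in Lemma 3(a) and summing a geometric series give
$$
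\sum_{r\in2^{\mathbb Z}}a_r1_{\{G_r\le\tau\}}\le2\tau,\qquad\sum_{r\in2^{\mathbb Z}}\mu_r\le4\delta F. \tag{7}
$$

**Lemma 5.** *Let $X\subset\{G_r\le4\}$ be compact, and let $N=\{\operatorname{dist}(\cdot,X)\le r\}$.*

*(i) On $N\cap\{G_r>\tau\}$ we have $1/r\le\mu_r$.*

*(ii) Let $z$ be a smooth field supported in $N$ with $|z|+r|\nabla z|\le a_r$. There is a Lipschitz field $w$ supported in $N$ such that $w=z$ on $\{G_r>\tau\}$, $|z-w|\le|z|$, and*
$$
r^{-1}|w|+|\operatorname{div}w|\le C\mu_r,\qquad|\nabla w|\le C_\tau\mu_r .
$$
*Here $C$ is independent of $\tau$. Also, $w=0$ if $r\delta\|F\|_\infty<1$.*

*Proof.* Choose $L\ge1$ with $L^{1/s-1}\le\delta$. Let $Q$ be a closed axis-parallel cube of side $2r$ that meets $N$. By Lemma 3,
$$
a_r(y)\le C,\qquad\int_{B(y,r)}F\le Cr^{n-1}\qquad(y\in Q). \tag{8}
$$
Fix $i\in\{1,\dots,n\}$. For $x\in Q$ define
$$
D_\lambda(x)=\max_{t:\,x+te_i\in Q}\Big(\min\big(r,d_\lambda(x+te_i)\big)-\frac{|t|}L\Big)_+,\qquad H(x)=\int_0^\infty D_\lambda(x)\,d\lambda .
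$$
Taking $t=0$ shows that $H\ge G_r$.

*Size of $H$.* Suppose $D_\lambda(x)>0$. Let $t$ attain the maximum, and put $y=x+te_i$ and $\ell=\min(r,d_\lambda(y))$. Then $D_\lambda(x)\le\ell$, $|t|\le\min(L\ell,2r)$, and $F>\lambda$ on $B(y,\ell)$. From (8) and (5),
$$
\lambda\ell^n\le Cr^{n-1},\qquad\lambda^s\frac{\ell}{|t|+\ell}\le M_i(F^s)(x)\le2\kappa F(x)^s .
$$
Using $|t|\le L\ell$, we get
$$
\lambda\le CL^{1/s}F(x). \tag{9}
$$
Using $|t|+\ell\le3r$ instead, we get
$$D_\lambda(x)\le Cr\min\{(r\lambda)^{-1/n},(F(x)/\lambda)^s\}.$$
Therefore, with a constant independent of $L$,
$$
H(x)\le C\int_0^\infty\min\big\{\xi^{-1/n},(rF(x))^s\xi^{-s}\big\}\,d\xi\le C\,(rF(x))^\beta. \tag{10}
$$

*Derivatives of $H$.* Write the maximum defining $D_\lambda$ as a maximum over the $i$-th coordinate of $y$, which ranges over a fixed interval. This shows that $D_\lambda$ is $1/L$-Lipschitz in $x_i$ and $1$-Lipschitz in each other variable. By (9), $D_\lambda(x)=0$ for $\lambda>CL^{1/s}F(x)$. As in Lemma 3(c), it follows that $H$ is Lipschitz on $Q$ and
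$$
|\nabla H|\le CL^{1/s}F\le CL\delta F,\qquad|\partial_iH|\le CL^{1/s-1}F\le C\delta F. \tag{11}
$$

*The cut-off.* Put $\eta_{Q,i}=\min\{1,(2H/\tau-1)_+\}$. It equals one on $Q\cap\{G_r>\tau\}$. Wherever it is positive, $H>\tau/2$, so (10) gives $1/r\le\delta F$ for a suitable $C_2$. This proves (i). Together with (11) and (8), it also gives
$$
a_r\big(r^{-1}\eta_{Q,i}+|\partial_i\eta_{Q,i}|\big)\le C\mu_r,\qquad a_r|\nabla\eta_{Q,i}|\le CL\mu_r\qquad\text{a.e. on }Q. \tag{12}
$$

Let $Q$ now range over the cubes of side $2r$ centred at points of $r\mathbb Z^n$. Take a partition of unity $0\le\psi_Q\in C_c^\infty(\operatorname{int}Q)$ with $|\nabla\psi_Q|\le C/r$. Define $w$ componentwise by
$$
w^i=\sum_{Q\cap N\ne\emptyset}\eta_{Q,i}\,\psi_Q\,z^i .
$$
In $\operatorname{div}w$, the function $\eta_{Q,i}$ is differentiated only in the direction $e_i$. So (12) and bounded overlap give the estimates in (ii). The remaining assertions follow from the properties of $\eta_{Q,i}$ just noted. ∎

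## 4. The iteration step

**Proposition 6.** *There is $A=A(n,q)$ with the following property. Let $F$ be admissible, let $g\in C_c^1(\mathbb R^n)$, and let $v$ be a measurable field such that*
$$
A|\nabla g|\le F,\qquad|v|\le1_{\{g\ge1\}},\qquad|\operatorname{div}v|\le F. \tag{13}
$$
*Then $\operatorname{div}v=\operatorname{div}u+\operatorname{div}v'$, where $u\in W^{1,q}(\mathbb R^n)^n$ and*
$$
|u|\le C1_{\{g\ge1/2\}},\quad\|\nabla u\|_q\le C\|F\|_q,\quad|v'|\le\tfrac141_{\{g\ge1/2\}},\quad|\operatorname{div}v'|\le\tfrac12F.
$$

*Proof.* We will choose $\tau$ large, and then $A$ large depending on $\tau$. Within the proof, $C$ is independent of both. Let $r_k=2^{-k}$, and write $a_k,G_k,\mu_k,\phi_k,p_k$ for the objects at scale $r_k$.

**Step 1: the relevant sets.** Put
$$
E_k=\{g\ge1\}\cap\{G_k\le4\},\qquad N_k=\{\operatorname{dist}(\cdot,E_k)\le r_k\},
$$
$$
U_k=\{\operatorname{dist}(\cdot,E_k)\le5r_k\}\cap\{G_k\le2C_1\tau\}.
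$$
By Lemma 3, $a_k\le C$ on $N_k$. We require $\tau$ to exceed this constant.

If $x\in U_k$ and $y\in E_k$ is a nearest point, then (3) and Lemma 3(b) give
$$|g(x)-g(y)|\le CA^{-1}(G_k(x)+G_k(y))\le C\tau/A.$$
So, for $A$ large,
$$
U_k\subset\{g\ge1/2\}\quad\text{for all }k. \tag{14}
$$
On $\{g\ge1\}$, inequality (4) gives $1\le CG_k/A+Cr_k^{-n}\|g\|_1$. So, for $A$ large, there is $k_0\in\mathbb Z$ with $E_{k_0}=\emptyset$. All sums below run over $k\ge k_0$.

**Step 2: decomposition into smooth pieces.** Define
$$
\sigma_k=\min\{1,(2-G_k)_+\},\qquad f_k=\operatorname{div}(\sigma_kv),\qquad b_k=\phi_k*f_k .
$$
The functions $\sigma_k$ increase with $k$ and are identically one for large $k$. Both $\sigma_kv$ and $\sigma_{k+1}v$ are supported in $E_k$, because $G_k\le2G_{k+1}$. In particular, $b_{k_0}=0$. By Lemma 3,
$$
|f_k|\le2F,\qquad0\le\sigma_{k+1}-\sigma_k\le r_kF,\qquad|b_k|+|b_{k+1}|\le Ca_k/r_k\le CF. \tag{15}
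$$

The function $\phi_{k+1}-\phi_k$ is radial and has mean zero. By Newton's theorem, the gradient $\Psi_k$ of its Newtonian potential is supported in $B(0,r_k)$. With the appropriate sign, $\operatorname{div}\Psi_k=\phi_{k+1}-\phi_k$ and $\Psi_k=r_k^{1-n}\Psi_0(\cdot/r_k)$. Set
$$
z_k=\Psi_k*f_k+\phi_{k+1}*\big((\sigma_{k+1}-\sigma_k)v\big).
$$
This field is smooth and supported in $N_k$. By (15) and Lemma 3(b),
$$
\operatorname{div}z_k=b_{k+1}-b_k,\qquad|z_k|+r_k|\nabla z_k|\le Ca_k .
$$
Since $a_k\le r_k\|F\|_\infty$, the series $Z=\sum z_k$ converges uniformly. Its sum has compact support, and $\operatorname{div}Z=\lim b_k=\operatorname{div}v$.

We claim that
$$
\|\nabla Z\|_q\le C\|F\|_q. \tag{16}
$$
The partial sum $Z_m=\sum_{k<m}z_k$ has divergence $b_m$, and $|b_m|\le CF$. To estimate its curl, put $h_k=r_k^{-1}(\sigma_{k+1}-\sigma_k)$. Where $h_k\ne0$ we have $1<G_k\le r_kF$. Hence
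$$\sum_kh_k\le F\sum_k(\sigma_{k+1}-\sigma_k)\le F.$$
The first term of $z_k$ is a gradient, so $|\operatorname{curl}z_k(x)|\le Cr_k^{-n}\int_{B(x,r_k)}h_k$. With $M$ the Hardy–Littlewood maximal operator, every $0\le\psi\in L^{q'}$ therefore satisfies
$$
\int\psi\,|\operatorname{curl}Z_m|\le C\int M\psi\sum_kh_k\le C\|\psi\|_{q'}\|F\|_q .
$$
The Calderón–Zygmund inequality $\|\nabla Z_m\|_q\le C(\|\operatorname{div}Z_m\|_q+\|\operatorname{curl}Z_m\|_q)$ and weak compactness now give (16).

**Step 3: cutting off.** Apply Lemma 5 with $X=E_k$ to a constant multiple of $z_k$, and multiply back, to obtain fields $w_k$. Only finitely many are nonzero. Put $W=\sum w_k$ and $u=Z-W$. By (7),
$$
|\operatorname{div}W|\le C\delta F,\qquad|\nabla W|\le C_\tau F. \tag{17}
$$
Thus $\|\nabla u\|_q\le C_\tau\|F\|_q$. Moreover, $|z_k-w_k|\le Ca_k1_{N_k\cap\{G_k\le\tau\}}$. By (7) and (14), $|u|\le C\tau1_{\{g\ge1/2\}}$.

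We have $\operatorname{div}v=\operatorname{div}u+\operatorname{div}W$. It remains to replace $W$ by a small field supported in $\{g\ge1/2\}$.

**Step 4: rerouting the error.** We prove that
$$
\Big|\int p\operatorname{div}W\Big|\le C\delta\tau\int_{\{g\ge1/2\}}|\nabla p|\qquad\text{for all }p\in C_c^\infty(\mathbb R^n). \tag{18}
$$
Define $\tilde p_k=p$ on $\{G_k\le\tau\}$ and $\tilde p_k=p_k$ elsewhere. The field $z_k-w_k$ vanishes on the open set $\{G_k>\tau\}$, so
$$\int p\operatorname{div}(z_k-w_k)=\int\tilde p_k\operatorname{div}(z_k-w_k).$$
Choose $m>k_0$ so large that $\tilde p_m=p$ and $w_k=0$ for $k\ge m$. Since $b_{k_0}=0$, summation by parts gives
$$
\begin{aligned}
\int p\operatorname{div}W
&=\int\tilde p_mb_m-\sum_{k<m}\int\tilde p_k\,(b_{k+1}-b_k-\operatorname{div}w_k)\\
&=\sum_{k<m}\int\Big[b_{k+1}(\tilde p_{k+1}-\tilde p_k)+(\tilde p_k-p_k)\operatorname{div}w_k-w_k\cdot\nabla p_k\Big].
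\end{aligned}
$$
The three terms in the bracket vanish outside $N_k$. Let $J_k$ be the function of Lemma 4 for $r=r_k$ and $T=2\tau$. On $N_k$, each term is bounded by $C\mu_kJ_k$:

- The first term vanishes where $G_k\le\tau$. Elsewhere on $N_k$, we have $|b_{k+1}|\le C/r_k\le C\mu_k$ by (15) and Lemma 5(i). If $G_{k+1}\le\tau<G_k$, then $G_k\le2\tau$ and $\tilde p_{k+1}-\tilde p_k=p-p_k$, so Lemma 4(i) applies. If $G_{k+1}>\tau$, the difference is $p_{k+1}-p_k$, so Lemma 4(ii) applies.
- The second term equals $1_{\{G_k\le\tau\}}(p-p_k)\operatorname{div}w_k$. Use Lemmas 4(i) and 5(ii).
- For the third term, use Lemmas 4(ii) and 5(ii).

By Fubini's theorem,
$$
\Big|\int p\operatorname{div}W\Big|\le C\sum_k\int_{N_k}\mu_kJ_k\le C\int|\nabla p(x)|\sum_k1_{U_k}(x)\,I_{4r_k}\mu_k(x)\,dx .
$$
Fix $x\in\bigcup_kU_k$, and let $j\ge k_0$ be the least index with $x\in U_j$. By (7) and Lemma 3(b), the inner sum is at most
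$$
I_{4r_j}\Big(\sum_k\mu_k\Big)(x)\le4\delta\,I_{4r_j}F(x)\le C\delta\,G_j(x)\le C\delta\tau .
$$
Together with (14), this proves (18).

**Step 5: choice of constants.** By (6), we can fix $\tau=\tau(n,q)$ so that $C\delta\le1/2$ in (17) and $C\delta\tau\le1/4$ in (18). Then fix $A$ as required in Step 1. Lemma 1 gives a field $v'$ with $\operatorname{div}v'=\operatorname{div}W$ and $|v'|\le\frac141_{\{g\ge1/2\}}$. ∎

## 5. Proof of Theorem B

**One level.** If $(v,g,F)$ satisfies (13), then so does $(4v',2g,2F)$. Iterating Proposition 6 gives fields $u^{(m)}$, $m\geq 0$, with
$$
|u^{(m)}|\le C1_{\{g>0\}},\qquad\|\nabla u^{(m)}\|_q\le C2^m\|F\|_q,
$$
$$
\Big|\operatorname{div}v-\sum_{l<m}4^{-l}\operatorname{div}u^{(l)}\Big|\le2^{-m}F.
$$
Hence $u=\sum_m4^{-m}u^{(m)}$ satisfies
$$
\operatorname{div}u=\operatorname{div}v,\qquad|u|\le C1_{\{g>0\}},\qquad\|\nabla u\|_q\le C\|F\|_q. \tag{19}
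$$

**Smooth data.** Let $v$ and $g$ be smooth and compactly supported, with $|v|\le g$. Choose $0\le\psi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}t)=1$ for $t>0$. Choose $\Theta\in C_c^\infty(\frac14,4)$ with $\Theta=1$ on $[\frac12,2]$. Put
$$
v_j=2^{-j-1}\psi(2^{-j}g)\,v,\qquad g_j=\Theta(2^{-j}g),\qquad Y_j=\{2^{j-2}<g<2^{j+2}\}.
$$
Then $|v_j|\le1_{\{g_j\ge1\}}$, $\ v=\sum_j2^{j+1}v_j$ in $L^1$, and
$$
|\operatorname{div}v_j|+A|\nabla g_j|\le C2^{-j}\big(|\operatorname{div}v|+|\nabla g|\big)1_{Y_j}.
$$
Apply Lemma 2 to the left side, and then (19). We obtain $u_j$ with $\operatorname{div}u_j=\operatorname{div}v_j$, $|u_j|\le C1_{Y_j}$, and
$$
2^{jq}\|\nabla u_j\|_q^q\le C\int_{Y_j}\big(|\operatorname{div}v|+|\nabla g|\big)^q .
$$
Since $u_j=0$ a.e. outside $Y_j$, also $\nabla u_j=0$ a.e. there. Each point lies in at most four of the sets $Y_j$. Thus $u=\sum_j2^{j+1}u_j$ converges in $W^{1,q}$ and has the required properties.

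**General data.** Apply the smooth case to $\phi_{1/R}*(\chi_Rv)$ and $\phi_{1/R}*(\chi_Rg)$. As $R\to\infty$, the divergences converge to $\operatorname{div}v$ in $L^q$, and the majorants converge to $g$ in $W^{1,q}$. The solutions are therefore bounded in $W^{1,q}$. Along a subsequence they converge weakly and a.e., and the majorants converge a.e. The limit proves Theorem B. ∎

## 6. Pressures and density

### Proof of Theorem C

The bound of $\|\nabla p\|_{-1}$ by $C$ times the infimum is immediate. For the converse, let $P=\|\nabla p\|_{-1}<\infty$. On $C_c^\infty(\Omega)^n$ define the seminorm
$$
[v]=\inf\{\|g\|:\ g\in\operatorname{Lip}_c(\Omega),\ g\ge|v|\}.
$$
For such $v$ and $g$, Theorem B gives a field $u$ with compact support in $\Omega$, with $\operatorname{div}u=\operatorname{div}v$ and $\|u\|\le C(\|\operatorname{div}v\|_q+\|g\|)$. Mollifying $u$ shows that $|\int p\operatorname{div}u|\le P\|u\|$. Hence
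$$
\Big|\int p\operatorname{div}v\Big|\le CP\big(\|\operatorname{div}v\|_q+[v]\big).
$$

By Hahn–Banach, the functional $(\operatorname{div}v,v)\mapsto\int p\operatorname{div}v$ extends to $L^q(\Omega)\times C_c^\infty(\Omega)^n$ with the same bound. Its restriction to the first factor is represented by some $p_0$ with $\|p_0\|_{q'}\le CP$. Then $p_1=p-p_0$ satisfies
$$
\Big|\int p_1\operatorname{div}v\Big|\le CP\,[v].
$$
For fields supported in a fixed compact set, $[v]$ is bounded by a multiple of $\|v\|_\infty$. So $p_1\in BV_{\rm loc}(\Omega)$. Taking the supremum over $|v|\le g$ gives $\int g\,d|Dp_1|\le CP\|g\|$ for all $0\le g\in\operatorname{Lip}_c(\Omega)$. Thus $\|\,|Dp_1|\,\|_{-1}\le CP$.

For the last assertion, write $\Phi(p)=(\Phi(p)-\Phi(p_1))+\Phi(p_1)$, and use $|\Phi(p)-\Phi(p_1)|\le|p_0|$ and $|D\Phi(p_1)|\le|Dp_1|$. ∎

### Proof of Theorem A

Let $u\in\widehat V_q(\Omega)$, and let $p\in L^\infty(\Omega)$ have $\|\nabla p\|_{-1}<\infty$. Approximating $u$ by test fields, not necessarily solenoidal, gives
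$$\langle\nabla p,\chi_Ru\rangle=-\int p\operatorname{div}(\chi_Ru).$$
Since $\chi_Ru\to u$ in $W_0^{1,q}(\Omega)^n$,
$$
\langle\nabla p,u\rangle=-\lim_{R\to\infty}\int p\,u\cdot\nabla\chi_R. \tag{20}
$$
If $u\in V_q(\Omega)$, the left side vanishes, so (1) holds.

Conversely, assume (1). Let $\Lambda\in W^{-1,q'}(\Omega)^n$ annihilate $C_{c,\sigma}^\infty(\Omega)$. By de Rham's theorem, which needs no boundary regularity [S, Lemma II.2.2.1], $\Lambda=\nabla p$ for some $p\in L^{q'}_{\rm loc}(\Omega)$.

Let $p^{(m)}=\max(-m,\min(m,p))$. By Theorem C, the gradients $\nabla p^{(m)}$ are bounded in $W^{-1,q'}(\Omega)^n$. They converge to $\Lambda$ as distributions, and hence weakly-$*$. By (20) and (1),
$$
\langle\Lambda,u\rangle=\lim_{m\to\infty}\langle\nabla p^{(m)},u\rangle=0 .
$$
Hahn–Banach now gives $u\in V_q(\Omega)$.

Finally,
$$
\Big|\int p\,u\cdot\nabla\chi_R\Big|\le C\|p\|_\infty\,R^{-1}|\Omega\cap B(0,2R)|^{1/q'}\,\|u\|_{L^q(\{|x|>R\})}.
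$$
Under the stated volume condition, and in particular if $|\Omega|<\infty$, this tends to zero along a sequence of radii. The limit in (20) exists, so (1) holds for every $u\in\widehat V_q(\Omega)$. ∎

## 7. Proof of Theorem D

**(a)** If $f=\operatorname{div}u$, take $g=|u|$. Conversely, extend $f$ by zero. Lemma 1 and Theorem B give $u\in W^{1,q}(\mathbb R^n)^n$ with $\operatorname{div}u=f$ and $|u|\le Cg$. Choose $0\le g_j\in\operatorname{Lip}_c(\Omega)$ converging to $g$ in $W^{1,q}$. Truncating each component of $u$ at $\pm Cg_j$ gives compactly supported fields that converge to $u$ in $W^{1,q}$. Hence $u\in W_0^{1,q}(\Omega)^n$.

**(b), lower bound.** We have $\mathcal B_q\ge n^{-1/2}$, since $|\operatorname{div}u|\le\sqrt n|\nabla u|$. Assume $\mathcal B_q<\infty$, and let $0<|E|\le|\Omega|/2$. Put
$$f=1_E-\frac{|E|}{|\Omega\setminus E|}1_{\Omega\setminus E}.$$
Then $f$ has mean zero and $\|f\|_q^q\le2|E|$. Also, $\int_Sf\ge|E|/2$ whenever $|S\triangle E|\le|E|/2$.

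Solving $\operatorname{div}u=f$ and approximating $u$, we find $\varphi\in C_c^\infty(\Omega)^n$ with $\|\nabla\varphi\|_q\le C\mathcal B_q|E|^{1/q}$ and $\|\operatorname{div}\varphi-f\|_1\le|E|/4$. For every $S$ in the definition of $\operatorname{Mod}_q(E)$,
$$
\int_{\Omega\cap\partial^*S}|\varphi|\,d\mathcal H^{n-1}\ge\int_S\operatorname{div}\varphi\ge|E|/4 .
$$
The competitor $g=4|\varphi|/|E|$ shows that $K_q\le C\mathcal B_q$.

**(b), upper bound.** Let $K_q<K<\infty$. We claim that every $h\in BV_{\rm loc}(\Omega)$ with median zero satisfies
$$
\|h\|_{q'}\le CK\,\big\|\,|Dh|\,\big\|_{-1}. \tag{21}
$$
By symmetry it suffices to estimate $h_+$. Put $S_t=\{h>t\}$. For $j\in\mathbb Z$, let $l_j$ be the length of the bounded interval
$$T_j=\{t>0:2^{-j-1}<|S_t|\le2^{-j}\}.$$
If $l_j>0$, put $E_j=\bigcup_{t\in T_j}S_t$. Then $2^{-j-1}<|E_j|\le\min(2^{-j},|\Omega|/2)$, and $|S_t\triangle E_j|\le|E_j|/2$ for $t\in T_j$. Choose a competitor $g_j$ for $\operatorname{Mod}_q(E_j)$ with $\int|\nabla g_j|^q\le CK^q2^{j(q-1)}$.

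For any finite set of such indices, put
$$g=\max_j2^{-j}l_j^{q'-1}g_j,\qquad\Sigma=\sum_j2^{-j}l_j^{q'}.$$
Then $\int|\nabla g|^q\le CK^q\Sigma$. The coarea formula gives
$$
\int g\,d|Dh|\ge\sum_j\int_{T_j}\int_{\Omega\cap\partial^*S_t}g\,d\mathcal H^{n-1}dt\ge\Sigma .
$$
Hence $\Sigma^{1/q'}\le CK\|\,|Dh|\,\|_{-1}$, and the same bound holds for the sum over all $j$.

On $[2^{-m-1},2^{-m}]$, the decreasing rearrangement of $h_+$ is at most $\sum_{j\le m}l_j$. By Young's convolution inequality on $\mathbb Z$,
$$
\|h_+\|_{q'}^{q'}\le\sum_m2^{-m}\Big(\sum_{j\le m}l_j\Big)^{q'}\le C\sum_j2^{-j}l_j^{q'} .
$$
This proves (21).

Now let $p\in L^{q'}(\Omega)$. Decompose it by Theorem C, and apply (21) to $p_1$ minus a median. We obtain
$$
\inf_{c\in\mathbb R}\|p-c\|_{q'}\le C(1+K)\|\nabla p\|_{-1}.
$$
Thus the adjoint of $\operatorname{div}:W_0^{1,q}(\Omega)^n\to L^q_0(\Omega)$ is bounded below. By duality, $\mathcal B_q\le C(1+K)$. ∎

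## 8. Proof of Theorem E

**(a)** For each finite union $U$ of rational balls, choose a countable $W^{1,q}$-dense subset of $C_{c,\sigma}^\infty(U)$. Enumerate all these fields, together with $0$, as $(\varphi_j)$. The sets $T_j=\{t:\operatorname{supp}\varphi_j\subset\mathcal O_t\}$ are open. By Theorem A, $\{\varphi_j:t\in T_j\}$ is dense in $\widehat V_q(\mathcal O_t)$ for every $t$.

Let $u$ belong to the space in the statement, and let $\varepsilon>0$. Let $I$ be a bounded interval containing the time projection of $\mathcal O$. For a.e. $t\in I$, let $j(t)$ be the least index with $t\in T_j$ and $\|u(t)-\varphi_j\|_{W^{1,q}}<\varepsilon$. This function is measurable, and $\sum_j1_{\{j(t)=j\}}\varphi_j$ is within $\varepsilon|I|^{1/\rho}$ of $u$. Keep finitely many terms, and approximate the $j$-th indicator in $L^\rho$ by a function in $C_c^\infty(T_j)$. This gives the required test field.

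**(b)** By Theorem A, it suffices to approximate $u\in C^\infty_{c,\sigma}(\Omega)$. Fix $r>0$ and $0\le\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ on the $4r$-neighbourhood of $\operatorname{supp}u$. Fix $\varphi\in C_c^\infty(\Omega)$ equal to one on $\operatorname{supp}\zeta$. By hypothesis, there are $\varphi_j\in C_c^\infty(\Omega_j)$ with $\varphi_j\to\varphi$ in $W^{1,q}$.

Let $A'$ be a large constant. Lemma 2 gives admissible weights $F^j\ge A'|\nabla(\varphi-\varphi_j)|$ with $\|F^j\|_q\to0$. Let $G^j$ be the associated potential at scale $r$. By Lemma 3, $G^j\to0$ in $W^{1,q}$. For large $j$ we also have $a_r\le2$ everywhere, since $a_r\le Cr^{1-n/q}\|F^j\|_q$.

By (4),
$$|\varphi-\varphi_j|\le CG^j/A'+Cr^{-n/q}\|\varphi-\varphi_j\|_q.$$
So, if $A'=A'(n,q)$ and $j$ are large, then $\varphi_j\ge1/2$ on the compact set
$$X_j=\operatorname{supp}\zeta\cap\{G^j\le4C_1\}.$$
In particular, $X_j\subset\Omega_j$.

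Put $\sigma^j=\min\{1,(2-G^j)_+\}$. Then $0\le1-\sigma^j\le rF^j$ and $|\nabla\sigma^j|\le F^j1_{\{G^j\le2\}}$. Hence $\sigma^ju\to u$ in $W^{1,q}$, and $\sigma^ju$ is supported in $X_j$. Since $\operatorname{div}u=0$, every $p\in C_c^\infty(\mathbb R^n)$ satisfies
$$
\int p\operatorname{div}(\sigma^ju)=\int(p-p_r)\,u\cdot\nabla\sigma^j+\int(1-\sigma^j)\,u\cdot\nabla p_r .
$$
Apply Lemma 4 with $T=2$, then Fubini's theorem and Lemma 3(b). The absolute value of the right side is at most
$$
C\|u\|_\infty\int\zeta\,G^j1_{\{G^j\le2C_1\}}|\nabla p|\le\int g_j|\nabla p|,
$$
where
$$
g_j=C\|u\|_\infty\,\zeta\min\{G^j,(4C_1-G^j)_+\}.
$$
The function $g_j$ is supported in $X_j$ and tends to zero in $W^{1,q}$.

Lemma 1 and Theorem B give fields $u_j$ supported in $X_j$, with $\operatorname{div}u_j=\operatorname{div}(\sigma^ju)$ and $u_j\to0$ in $W^{1,q}$. The field $\sigma^ju-u_j$ is divergence-free and compactly supported in $\Omega_j$, so it belongs to $V_q(\Omega_j)$ by mollification. It converges to $u$. ∎
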